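\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\AAA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\sG}{\mathsf{G}}
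\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\Fl}{\mathscr{F}\ell}

\title[The generic part of the cohomology of orthogonal groups]{On the generic part of the cohomology of orthogonal locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a torsion vanishing theorem for locally symmetric spaces which are not Shimura varieties. For the orthogonal group of a rational quadratic form of signature $(a,b)$ with $b\geq 2$, the generic part of the mod $\ell$ cohomology vanishes in all degrees less than $a$. There is a similar bound over every totally real field. In the same degrees we bound the degenerate Whittaker models of the cohomology, at arbitrary level and at all primes $p\neq\ell$. The proof combines geometric Sen theory with an approximation of cycles by sub-Shimura varieties. It uses neither the trace formula nor Galois representations.
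\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\subsection{Main results}
The torsion vanishing theorems which began with \cite{CS17,CS24} say that a system of Hecke eigenvalues that is generic at one prime does not occur below the middle degree in the cohomology of a Shimura variety. One expects a similar statement for every locally symmetric space, but the proofs rely on the algebraic structure. Here we establish such a statement, in a range of degrees, for orthogonal groups whose symmetric spaces need not be Hermitian.

Let $F$ be a totally real field and $V$ a non-degenerate quadratic space over $F$ of dimension $m\geq 3$. Write $(a_\sigma,b_\sigma)$ for its signature at a real place $\sigma$. Put $\sG=\mathrm{Res}_{F/\QQ}\SO(V)$. Let $\sG(\RR)^+$ be the identity component of $\sG(\RR)$, and let $K_\infty\subseteq \sG(\RR)^+$ be a maximal compact subgroup. A neat open compact subgroup $K\subseteq\sG(\AAA_f)$ defines a manifold
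$$Y_K=\sG(\QQ)\backslash\big(\sG(\RR)/K_\infty\times\sG(\AAA_f)/K\big)$$
of dimension $d=\sum_\sigma a_\sigma b_\sigma$. The lowest degree to which tempered representations contribute is $q_0=\sum_\sigma\lfloor a_\sigma b_\sigma/2\rfloor$.

Fix a prime $p$ and a place $v\mid p$ of $F$, with residue field $\FF_q$. Put $V_v=V\otimes_FF_v$ and $G=\SO(V_v)$. Let $R=\ZZ[1/p,\mu_{p^\infty}]\subseteq\CC$, and let $\Lambda$ be an $R$-algebra. The main example is $\Lambda=\overline\FF_\ell$ with $\ell\neq p$.

Suppose first that $K=K^vK_v$ with $K_v\subseteq G$ hyperspecial. Let $\Delta_v\in\ZZ[1/p][K_v\backslash G/K_v]$ be the Hecke operator whose Satake transform is
$$s\mapsto L(1,s,\Ad)^{-1}=\det\big(1-q^{-1}\Ad(s)\mid\hat{\mathfrak g}\big).$$

\begin{defn}\label{def-generic}
A maximal ideal $\fm$ of $\overline\FF_\ell[K_v\backslash G/K_v]$ is \emph{generic} if $\Delta_v\notin\fm$. Equivalently, its unramified $L$-parameter satisfies $H^2(W_{F_v},\hat{\mathfrak g})=0$.
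\end{defn}

The definition in \cite[Definition 1.1]{YZ} has $\hat{\mathfrak g}/\hat{\mathfrak t}$ in place of $\hat{\mathfrak g}$. The two notions agree when $\ell\nmid q^2-1$. The following expectation is a local form of the vanishing conjecture of Calegari--Geraghty \cite{CG}. For Shimura varieties it is contained in the conjecture of Hamann--Lee \cite{HL}.

\begin{conj}\label{conj}
If $\fm$ is generic, then $H^i(Y_K,\overline\FF_\ell)_\fm=0$ for $i<q_0$.
\end{conj}

The closest earlier results are the following.
\begin{enumerate}
\item For unitary Shimura varieties, the analogous statement is due to Caraiani--Scholze \cite{CS17,CS24} and Koshikawa \cite{Kos}. A quantitative version for $\mathrm{U}(n,n)$, in terms of a Hecke operator, is given in \cite{AHTW}.
\item Further Shimura varieties were treated in \cite{HL,DHKZ}, and compact orthogonal ones by Peng \cite{Pen}. For intersection cohomology, see \cite{CHZ}.
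\item Yang--Zhu \cite{YZ} treated all Shimura varieties of abelian type, for $p>2$ and $\ell$ greater than the Coxeter number. Their theorem is our starting point. It concerns $Y_K$ when the symmetric space is Hermitian, which for $m\geq5$ means that $\min(a_\sigma,b_\sigma)\in\{0,2\}$ for all $\sigma$.
\item For general signatures, Bergeron--Millson--Moeglin \cite{BMM} studied the complex cohomology in low degrees through Arthur's classification. This method does not see torsion. Topological methods, such as homological stability \cite{vdK} and the growth estimates of \cite{ABFG}, do see torsion, in a range of degrees governed by the rank.
\end{enumerate}

From now on we fix a real place $\sigma_0$ with $b_{\sigma_0}\geq2$, and put
\begin{equation}\label{eq-beta}
\beta(V)=\max\big(\{b_{\sigma_0}\}\cup\{b_\sigma+2:\sigma\neq\sigma_0\}\big),\qquad r(V)=m-\beta(V).
\end{equation}
Rescaling the form does not change $\sG$, and lets us exchange $a_\sigma$ with $b_\sigma$ at any set of places. If $V$ has signature $(a,b)$ at $\sigma_0$ and is positive definite at the other real places, then $r(V)=a$.

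\begin{thm}\label{thm-hecke}
Let $K=K^vK_v$ be neat, with $K_v$ hyperspecial. Then $\Delta_v$ annihilates $H^i(Y_K,\Lambda)$ for $i<r(V)$, and $H^i_c(Y_K,\Lambda)$ for $i>d-r(V)$. In particular, for every $\ell\neq p$, Conjecture \ref{conj} holds in all degrees $i<r(V)$.
\end{thm}

\begin{eg}
Let $F=\QQ$ and let $V$ have signature $(19,3)$. This is the case of the K3 lattice, up to sign. The manifold $Y_K$ has odd dimension $57$ and real rank $3$. The generic part of its mod $\ell$ cohomology vanishes in degrees $0,\dots,18$.
\end{eg}

Theorem \ref{thm-hecke} accompanies a result at arbitrary level, which also restricts the non-generic part. Now $G$ may be ramified. For an open compact subgroup $K^v$ away from $v$, consider the smooth $G$-representation
$$H^i(K^v,\Lambda)=\varinjlim_{K_v}H^i(Y_{K^vK_v},\Lambda).$$
Let $\psi(x)=e^{2\pi\sqrt{-1}x}$, a character $\QQ_p/\ZZ_p\to R^\times$. A \emph{Whittaker pair} $(\nu,\xi)$ consists of an $F_v$-rational cocharacter $\nu$ of $\SO(V_v)$, whose weights on $V_v$ all have the same parity, and an element $\xi\in\so(V_v)$ of weight $-2$. It defines a unipotent group $N=G\cap(1+\End(V_v)_{>0})$ with a character
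$$\psi_\xi(n)=\psi\big(\Tr_{F_v/\QQ_p}\tr(\xi(n-1))\big).$$
If $G$ is quasi-split, the generic characters of a maximal unipotent subgroup arise by taking for $\nu$ the sum of the positive coroots and for $\xi$ a regular nilpotent element.

\begin{thm}\label{thm-whittaker}
Let $i<r(V)$, and let $(\nu,\xi)$ be a Whittaker pair. If $\xi$ is regular, or if $\xi$ has rank at least $i+2$, then
$$H^i(K^v,\Lambda)_{N,\psi_\xi}=0.$$
In particular, $H^i(K^v,\overline\FF_\ell)$ has no generic subquotient.
\end{thm}

\begin{rmk}
We do not prove all of Conjecture \ref{conj}. In signature $(a,b)$ it predicts vanishing below $\lfloor ab/2\rfloor$, and we reach $a$. This is the full range for $b=2$, about two thirds of it for $b=3$, and half of it for $b=4$. The method says nothing about real hyperbolic manifolds, where $b=1$.
\end{rmk}

\subsection{Overview of the proof}
The proof in \cite{YZ} expresses the cohomology through a sheaf on the stack of isocrystals, and applies the categorical local Langlands correspondence. We have no such sheaf for $Y_K$. However, $Y_K$ contains many orthogonal Shimura varieties, attached to subspaces $W\subseteq V$. Localization at $\fm$ is not compatible with restriction to them. We therefore use another notion of genericity, which is compatible.

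To a linear form $\lambda$ on $\End(V_v)$ we attach characters $\chi_{\lambda,k}$ of the congruence subgroups of level $p^k$. We also attach an integer $\delta(\lambda)\geq0$, the dimension of a variety of isotropic eigenlines. It is zero for regular $\lambda$. The precise definitions, including that of the arithmetic groups $\Gamma_k$, are in \S\ref{sec-local}.

\begin{thm}[Theorem \ref{thm-main}]\label{thm-main-intro}
For large $k$, we have $H_i(\Gamma_k,\chi_{\lambda,k})=0$ for
$$i<m-\max\big(\beta(V),\delta(\lambda)+2\big).$$
\end{thm}

Theorem \ref{thm-whittaker} follows by Rodier's approximation of $(N,\psi_\xi)$ by compact subgroups \cite{Rod,MW}. Theorem \ref{thm-hecke} uses in addition the unramified computation of Lapid--Mao \cite{LM}. We prove Theorem \ref{thm-main-intro} by induction on the maximum that appears in it.

In the initial case, $Y_K$ is a Shimura variety and $\delta(\lambda)=0$. The geometric Sen operator of Pan \cite{Pan} and Rodr\'iguez Camargo \cite{RC1,RC2} turns $\lambda$ into a $1$-form at infinite level. Its zeros lie over finitely many points of the flag variety, hence inside an affinoid. Elsewhere, $\chi_{\lambda,k}$ restricts to a non-trivial character sheaf on the orbits of a small flow, so it has no cohomology there. Artin vanishing then applies. This is analogous to the use of holomorphic $1$-forms by Green--Lazarsfeld \cite{GL}. The passage to small discs on which a wild cover becomes linear is modelled on the ramification theory of Abbes--Saito \cite{AS}.

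The inductive step is topological. We triangulate a skeleton of $\Gamma_j\backslash\sG(\RR)^+$ finely, and label its vertices by vectors of $V$. Weak approximation lets us impose two conditions on the orthogonal complement $W$ of the labels of each simplex. At the real places, $W$ is one step closer to Hermitian type. At $v$, the restriction of $\lambda$ to $W$ is one step closer to being regular. We conclude by the spectral sequence for the stabilizers, as in homological stability \cite{vdK} and in \cite{ABFG}. No connectivity theorem for the complex of labels is needed.

\subsection{Notations and conventions}
We write $\sG(\QQ)^+=\sG(\QQ)\cap\sG(\RR)^+$. A character with values in $R^\times$ also denotes the corresponding $\Lambda$-module of rank one. Rigid analytic spaces are viewed as adic spaces, and their \'etale cohomology is that of \cite{Hub}. For an integer $\rho\geq0$, we let $D_\rho$ be the closed disc of radius $|p|^\rho$ about $0$, a group under addition.

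\section{Characters of congruence subgroups}\label{sec-local}
This section is local at $v$. We define the characters $\chi_{\lambda,k}$, study their restriction to subspaces in general position, and relate them to Whittaker models and to $\Delta_v$.

\subsection{The characters $\chi_{\lambda,k}$}
Let $\cA\subseteq\End_{F_v}(V_v)$ be a $\ZZ_p$-lattice with $\cA\cdot\cA\subseteq\cA$. We call it a \emph{multiplicative lattice}. For $k\geq1$ put
$$K_k=K_k(\cA)=G\cap(1+p^k\cA).$$
These pro-$p$ groups form a basis of neighborhoods of $1$, and they are torsion free for $k\geq2$. The group $K_1$ normalizes $\cA$ and every $K_k$. For $h\leq k$, the map $g\mapsto p^{-k}(g-1)$ embeds the group $K_k/K_{k+h}$ in $\cA/p^h\cA$. Hence each $\lambda\in\cA^\vee=\Hom(\cA,\ZZ_p)$ defines a character
$$\chi_{\lambda,k}\colon K_k\to R^\times,\qquad g\mapsto\psi\big(p^{-2k}\lambda(g-1)\big).$$
We extend $\lambda$ linearly over $\QQ_p$, and define $\xi_\lambda\in\so(V_v)$ by
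$$\lambda(X)=\Tr_{F_v/\QQ_p}\tr(\xi_\lambda X),\qquad X\in\so(V_v).$$
Given $K^v$, we put $\Gamma_k=\sG(\QQ)^+\cap K^vK_k$.

\begin{defn}
For $\xi\in\so(V_v)$, let $E(\xi)$ be the variety of $\xi$-stable isotropic lines in $V_v\otimes\overline F_v$. Put $\delta(\xi)=\max(0,\dim E(\xi))$ and $\delta(\lambda)=\delta(\xi_\lambda)$.
\end{defn}

\begin{eg}\label{eg-delta}
Let $\xi$ be nilpotent. Then $E(\xi)$ consists of the isotropic lines in $\ker\xi$, so $\delta(\xi)\leq m-1-\operatorname{rank}\xi$. If $\xi$ is regular, it lies in a unique Borel subalgebra, and $\delta(\xi)=0$.
\end{eg}

Let $W\subseteq V_v$ be a non-degenerate subspace. We extend endomorphisms of $W$ by zero on $W^\perp$, and isometries of $W$ by the identity. Then $\cA_W=\cA\cap\End(W)$ is a multiplicative lattice, and
\begin{equation}\label{eq-restrict}
K_k(\cA)\cap\SO(W)=K_k(\cA_W),\qquad \chi_{\lambda,k}|_{K_k(\cA_W)}=\chi_{\lambda_W,k},
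\end{equation}
where $\lambda_W=\lambda|_{\cA_W}$. The element attached to $\lambda_W$ is the \emph{compression} of $\xi_\lambda$ to $W$, that is, the restriction of $\xi_\lambda$ followed by the orthogonal projection to $W$.

\begin{lemma}\label{lem-position}
Let $\delta\geq1$ and $1\leq r\leq m-3$. Let $\mathcal U\subseteq\so(V_v)\times V_v^r$ be the set of $(\xi,u_1,\dots,u_r)$ with the following property. For each non-empty $I\subseteq\{1,\dots,r\}$, the Gram matrix of $(u_c)_{c\in I}$ is invertible, and the compression $\xi_I$ of $\xi$ to $\langle u_c:c\in I\rangle^\perp$ satisfies $\delta(\xi_I)\leq\delta-1$. Then $\mathcal U$ is open, and its fiber over any $\xi$ with $\delta(\xi)\leq\delta$ is non-empty.
\end{lemma}
\begin{proof}
The conditions are Zariski open, by semicontinuity of fiber dimension for proper morphisms. Finitely many non-empty Zariski open subsets of an affine space have a common $F_v$-point. So we may treat one $I$ at a time, over $\overline F_v$. Compressing repeatedly, it suffices to show that the compression $\xi'$ of $\xi$ to $u^\perp$ satisfies $\delta(\xi')\leq\max(\delta(\xi)-1,0)$ for general $u$.

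A point of $E(\xi')$ is spanned by an isotropic vector $x\perp u$ with $\xi x\in\langle x,u\rangle$. The points which also belong to $E(\xi)$ lie in a general hyperplane section of $E(\xi)$. For the others, let $Q$ be the quadric of isotropic lines and consider the morphism
$$(Q\setminus E(\xi))\times\AAA^1\to\mathbb P(V_v),\qquad([x],z)\mapsto[(\xi-z)x].$$
These points come from its fiber over $[u]$. The source has dimension at most $m-1$, which is the dimension of the target. Thus a general fiber is finite.
\end{proof}

\subsection{Whittaker models}
The following lemma is the argument of Rodier \cite{Rod}; see also \cite{MW}.

\begin{lemma}\label{lem-rodier}
Let $(\nu,\xi)$ be a Whittaker pair. There exist a multiplicative lattice $\cA$, an element $\lambda\in\cA^\vee$ with $\xi_\lambda=\xi$, and an increasing sequence of open compact subgroups $N_k$ with union $N$, with the following property. Let $\pi$ be a smooth $\Lambda[G]$-module whose $(K_k,\chi_{\lambda,k})$-eigenspace is zero for all large $k$. Then for any open compact subgroup $K_v$, and for all large $k$,
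\begin{equation}\label{eq-average}
\int_{N_k}\psi_\xi(n)^{-1}nx\,dn=0\qquad\text{for all }x\in\pi^{K_v}.
\end{equation}
In particular $\pi_{N,\psi_\xi}=0$.
\end{lemma}
\begin{proof}
Put $\lambda(X)=\Tr_{F_v/\QQ_p}\tr(\xi X)$ for $X\in\End(V_v)$. It depends only on the weight $2$ component of $X$. Choose a lattice $L\subseteq V_v$ graded by $\nu$, and put $\cA=p^e\End(L)$, with $e\geq0$ so large that $\lambda\in\cA^\vee$. Then $\cA=\bigoplus_w\cA_w$, where $w$ runs over even integers.

Let $\overline P=G\cap\End(V_v)_{\leq0}$. By successive approximation, every element of $1+p^k\cA$ is a product of an element of $1+p^k\cA_{>0}$ and an element of $1+p^k\cA_{\leq0}$. Such a factorization is unique in the big cell of $\GL(V_v)$. The involution defining the orthogonal group preserves both factors of the big cell. It follows that $K_k=(K_k\cap N)(K_k\cap\overline P)$.

Put $t=\nu(p^{-k})$ and
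$$J_k=tK_kt^{-1}=G\cap\Big(1+\bigoplus_wp^{k-kw}\cA_w\Big).$$
The groups $N_k=J_k\cap N$ increase to $N$, and the groups $J_k\cap\overline P$ shrink to $1$. The character $g\mapsto\chi_{\lambda,k}(t^{-1}gt)$ of $J_k$ is $g\mapsto\psi(\lambda(g-1))$. It equals $\psi_\xi$ on $N_k$, and it is trivial on $J_k\cap\overline P$. Once $J_k\cap\overline P\subseteq K_v$, the integral in \eqref{eq-average}, normalized to have total mass $1$, is the projection of $x$ to the eigenspace of this character. That eigenspace is zero.
\end{proof}

\subsection{The operator $\Delta_v$}
Suppose that $K_v$ is hyperspecial. Choose $(\nu,\xi)$ so that $N$ is maximal unipotent and $\psi_\xi$ is a generic character which is unramified with respect to $K_v$. Let $\omega_s$ be the spherical function with Satake parameter $s$, normalized by $\omega_s(1)=1$. We use the formula of \cite[Proposition 2.14]{LM}. It says that, for each $s$ and all sufficiently large open compact subgroups $N'\subseteq N$,
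\begin{equation}\label{eq-LM}
\sum_{n\in N'/(N\cap K_v)}\psi_\xi(n)^{-1}\omega_s(n)=\frac{q^{\dim G}}{|\overline K_v|}\,L(1,s,\Ad)^{-1}.
\end{equation}
Here $\overline K_v$ is the reductive quotient of $K_v$. The constant is the number denoted $\Delta_G(1)$ in \cite{LM}, evaluated by Steinberg's formula for $|\overline K_v|$.

\begin{lemma}\label{lem-delta}
Let $k$ be large. Let $K'$ be an open subgroup of $\ker(K_v\to\overline K_v)$ contained in $nK_vn^{-1}$ for all $n\in N_k$. Then
$$\sum_{n\in N_k/(N\cap K_v)}\psi_\xi(n)^{-1}\,[K_v\cap nK_vn^{-1}:K']\,[K_vnK_v]\ \in\ p^{\ZZ}\Delta_v$$
in $R[K_v\backslash G/K_v]$.
\end{lemma}
\begin{proof}
For each $k_0$, the parameters $s$ for which \eqref{eq-LM} holds with $N'=N_k$ for all $k\geq k_0$ form a Zariski closed set. These countably many sets cover an irreducible complex variety, so one of them is the whole variety. The operator $[K_vnK_v]$ has eigenvalue $[K_v:K_v\cap nK_vn^{-1}]\,\omega_s(n)$. Hence, for large $k$, the Satake transform of the sum is $[K_v:K']$ times the right side of \eqref{eq-LM}. Finally, $[K_v:K']/|\overline K_v|$ is a power of $p$.
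\end{proof}

\section{Generic part of the cohomology of orthogonal Shimura varieties}\label{sec-shimura}
Here we prove the initial case of the induction. Throughout the section $\Lambda=\overline\FF_\ell$ with $\ell\neq p$. No constant will depend on $\ell$ or on the map $R\to\Lambda$.

\begin{thm}\label{thm-shimura}
Suppose that $\beta(V)=2$. Fix $K^v$, a multiplicative lattice $\cA$, and a compact set $\Omega\subseteq\cA^\vee$ on which $\delta=0$. Then there is $k_0$ such that $H_i(\Gamma_k,\chi_{\lambda,k})=0$ for all $k\geq k_0$, $\lambda\in\Omega$ and $i<m-2$.
\end{thm}

\subsection{Sen operators on a disc}
Let $C$ be a complete algebraically closed extension of $\QQ_p$, and fix $\ZZ_p(1)\simeq\ZZ_p$ over $C$. Let $P$ be a pro-\'etale torsor, under a compact $p$-adic Lie group $J$, over a smooth rigid space. Its \emph{geometric Sen operator} sends a vector field $\partial$ linearly to an element
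$$\theta(\partial)\in\operatorname{Lie}J\otimes_{\QQ_p}\hO(P).$$
It is compatible with pullback and with change of group, and it has a logarithmic version \cite[Theorems 3.3.2 and 3.3.4]{RC1}. By its construction in toric charts, it is also compatible with extension of $C$.

We recall that construction for $J\subseteq\GL_h(\ZZ_p)$ and the circle $\TT=\{|T|=1\}$. Put $S=\cO_C\langle T^{\pm1}\rangle$ and $S_\infty=\cO_C\langle T^{\pm1/p^\infty}\rangle$. Let $\TT_\infty\to\TT$ be the corresponding perfectoid cover, let $\gamma$ be the generator of its Galois group, and put $P_\infty=P\times_\TT\TT_\infty$. Suppose that $B\in\GL_h(\hO(P_\infty))$ satisfies
\begin{equation}\label{eq-decompletion}
g^*B=g^{-1}B\quad(g\in J),\qquad\gamma^*B=BA,
\end{equation}
with $A\in\GL_h(S)$ close to $1$. Then, up to a sign fixed by conventions,
\begin{equation}\label{eq-sen}
\theta(T\partial_T)=B\log(A)B^{-1}.
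\end{equation}

\begin{lemma}\label{lem-reduce}
Let $i\geq4$. A $K_i(\cA)$-torsor on $D_\rho$ admits a reduction to $K_{i+4}(\cA)$ over $D_{\rho+6}$.
\end{lemma}
\begin{proof}
The group $K_i/K_{i+4}$ is abelian and killed by $p^4$. As $\operatorname{Pic}(D_\rho)=0$, a torsor under it is split by extracting $p^4$-th roots of finitely many units $f$ with $f(0)=1$. On $D_{\rho+6}$ we have $|f-1|\leq|p|^6$, so $\exp(p^{-4}\log f)$ converges there.
\end{proof}

\begin{prop}\label{prop-disc}
There is a positive integer $c$, depending only on $\cA$, with the following property. Let $k\geq1$, $j\geq2$, $M\geq k+c$ and $\lambda\in\cA^\vee$. Let $P$ be a $K_M(\cA)$-torsor on the unit disc $D_0$, with coordinate $t$. Suppose that
\begin{equation}\label{eq-bounds}
|p|^{2k-j}\leq|\lambda(\theta(\partial_t))|\leq|p|^{2k-2j+4}
\end{equation}
at every point of $P$. Then the rank one local system $\cL$ defined by $P$ and $\chi_{\lambda,k}$ satisfies $R\Gamma(D_j,\cL)=0$.
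\end{prop}
\begin{proof}
Choose a $\ZZ_p$-basis of an $\cA$-stable lattice in $V_v$, so that $\cA$ consists of $h\times h$ matrices over $\ZZ_p$. Extend $\lambda$ to all matrices by a fixed linear projection onto $\cA[1/p]$. We write $x=O(p^n)$ if $|x|\leq|p|^{n-c'}$ for a constant $c'$ depending only on $\cA$. We take $c$ large compared with the finitely many such constants below.

Let $\eta\colon K_M\to\ZZ/p^M$ be the homomorphism $g\mapsto p^{-M}\lambda(g-1)$. The pushout of $P$ by $\eta$ is the Kummer torsor of a unit $f$ on $D_0$ with $f(0)=1$. Put $\varphi=p^Mf'/f$. Let $\TT\subseteq D_0$ be the circle with coordinate $T=1+t$. We claim that
\begin{equation}\label{eq-kummer}
\varphi=\pm\lambda(\theta(\partial_t))+O(p^{2M})\qquad\text{on }P|_\TT.
\end{equation}

\emph{Step 1: decompletion.} We solve \eqref{eq-decompletion} with $B-1=O(p^M)$ and $A-1=O(p^M)$, by the usual Tate--Sen argument; compare \cite{Fal}. Let $\mathbb L$ be the $\ZZ_p$-local system of rank $h$ attached to $P$. It is trivialized modulo $p^M$. The group $H^1(\TT_\infty,\mathbb L\otimes\hO^+)$ is almost zero \cite[Lemma 4.12]{Sch13}, so $p$ times this trivialization lifts to sections over $\TT_\infty$. Dividing by $p$ gives $B$ and $A$, both congruent to $1$ modulo $p^{M-1}$, except that $A$ has entries in $S_\infty$.

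Write $S_\infty=S\oplus S'$, where $S'$ is topologically spanned by the non-integral powers of $T$. On $S'[1/p]$, the operator $\gamma-1$ has an inverse of norm at most $|p|^{-1}$. Let $A'$ be the $S'$-component of $A$, solve $(\gamma-1)Z=-A'$, and replace $B$ by $B(1+Z)$. The new $S'$-component has norm at most $|p|^{M-2}|A'|$. Iterating gives the required $B$ and $A$. By \eqref{eq-sen},
\begin{equation}\label{eq-A}
T\theta(\partial_t)=\pm(A-1)+O(p^{2M}).
\end{equation}

\emph{Step 2: proof of \eqref{eq-kummer}.} The function $b=\lambda(B-1)\in\hO^+(P_\infty)$ satisfies
$$g^*b-b=-\lambda(g-1)+O(p^{2M}),\qquad\gamma^*b-b=\lambda(A-1)+O(p^{2M}).$$
For $x\in S$, write $\langle x\rangle$ for the pro-\'etale cohomology class on $\TT$ of the cocycle $\gamma\mapsto x$. Write $[f]\in H^1(\TT,\hO^+)$ for the image of the Kummer class of $f$. The two equations give
$$p^M[f]=\pm\langle\lambda(A-1)\rangle\qquad\text{in }H^1(\TT,\hO^+/p^{2M-c'})$$
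for a suitable $c'$.

The group $H^1(\TT,\hO^+)$ is almost isomorphic to $S\oplus S'/(\gamma-1)S'$, and the second summand is killed by $p$. There is a similar decomposition modulo $p^{2M-c'}$. After inverting $p$ we have $[f]=\pm\langle Tf'/f\rangle$, by \cite[Lemma 3.24]{SchSurvey}. Hence $p^M[f]=\pm\langle T\varphi\rangle$ integrally. Projecting to the first summand gives $T\varphi=\pm\lambda(A-1)+O(p^{2M})$. Together with \eqref{eq-A}, this is \eqref{eq-kummer}.

\emph{Step 3: linearization.} Since $M\geq k+c$, the error in \eqref{eq-kummer} has absolute value at most $|p|^{2k}$. So $\varphi$ satisfies the bounds \eqref{eq-bounds} on $\TT$. This circle contains $t=0$ and the Gauss point of $D_0$. Writing $\varphi=\sum_{n\geq0}\varphi_nt^n$, we obtain
$$|\varphi_0|\geq|p|^{2k-j},\qquad|\varphi_n|\leq|p|^{2k-2j+4}.$$
Also $|\varphi_n|\leq|p|^M$, because $|f'/f|\leq1$. In particular $M\leq2k-j$.

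On $D_j$ we have $|t^n/n|\leq|p|^{2j-1}$ for $n\geq2$. Therefore $\int_0^t\varphi=\varphi_0t+p^{2k}u$, with $|u|\leq|p|^3$ on $D_j$. It follows that
$$f=\exp(p^{-M}\varphi_0t)\cdot\exp(u)^{p^{2k-M}}\qquad\text{on }D_j.$$
The restriction of $\chi_{\lambda,k}$ to $K_M$ is $\eta$ followed by a faithful character of $\ZZ/p^{2k-M}$. Thus $\cL|_{D_j}$ is the pullback of a Kummer sheaf of order $p^{2k-M}$ along the homomorphism
$$D_j\to\GG_m,\qquad t\mapsto\exp(p^{-M}\varphi_0t).$$
Consequently $\mathrm{add}^*\cL\simeq\cL\boxtimes\cL$ on $D_j\times D_j$. Moreover $\cL|_{D_j}$ is non-trivial, since $\exp(p^{-2k}\varphi_0t)$ does not converge on $D_j$.

\emph{Step 4: vanishing.} Push $\mathrm{add}^*\cL$ forward along the first projection. The automorphism $(x,y)\mapsto(x,x+y)$ and base change show that the result is the constant complex $R\Gamma(D_j,\cL)$. By Step 3 it is also $\cL\otimes R\Gamma(D_j,\cL)$. Since $\cL|_{D_j}$ has no non-zero global section, $R\Gamma(D_j,\cL)=0$.
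\end{proof}

\subsection{The Hodge--Tate period map}
Suppose that $\beta(V)=2$, and put $n=m-2$. Thus $V$ has signature $(n,2)$ at $\sigma_0$ and is positive definite at the other real places. The oriented negative planes at $\sigma_0$ define a Shimura datum of abelian type for $\sG$. Its Shimura varieties have dimension $n$, and their complex points are the $Y_K$.

Choose an isomorphism $\CC\simeq\CC_p$ under which $\sigma_0$ induces the place $v$, and let $\tau\colon F_v\to\CC_p$ be the resulting embedding. The flag variety $\Fl$ is the quadric of isotropic lines in $V_v\otimes_\tau\CC_p$. For $x\in\Fl$, let $\fn_x$ be the nilpotent radical of the stabilizer of $x$ in $\so(V_v\otimes_\tau\CC_p)$.

Fix a neat level $K^pK_p$. Let $X$ be the adic Shimura variety over $\CC_p$, let $X^*$ be its minimal compactification, and let $X^\tor$ be a smooth projective toroidal compactification. At deeper level at $p$ we use the normalizations of $X^\tor$, which are finite Kummer \'etale over it. Write $X^*_\infty$ and $X^\tor_\infty$ for the limits. We need two known facts about the period map $\pi_\HT\colon X^\tor_\infty\to\Fl$.

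\begin{thm}\label{thm-HT}
\begin{enumerate}
\item The map $\pi_\HT$ factors through $X^*_\infty$. Each point of $\Fl$ has arbitrarily small open neighborhoods whose preimage in $X^*_\infty$ is the preimage of an affinoid open subset at some finite level.
\item At each $y\in X^\tor_\infty$, the geometric Sen operator of the torsor $X^\tor_\infty\to X^\tor$ maps the logarithmic tangent space isomorphically onto $\fn_{\pi_\HT(y)}$.
\end{enumerate}
\end{thm}
\begin{proof}
Part (1) is due to Scholze \cite[Theorem IV.1.1]{Sch15} for Hodge type. For abelian type see \cite[\S4.4]{BP}, and also \cite{HJ}. Part (2) is the computation of the geometric Sen operator in \cite{RC2}, stated in dual form in \S1.1 there.
\end{proof}

\subsection{Proof of Theorem \ref{thm-shimura}}
By the Hochschild--Serre spectral sequence, we may replace $K^v$ by an open normal subgroup whenever we wish. So we assume that $K^v=K^pK_p^v$, with $K^p$ neat and $K_p^v$ the component at the other places above $p$. We take $K_p=K_p^vK_4$ as the initial level.

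Let $X_k$ be the Shimura variety of level $K^vK_k$, and let $\cL_{\lambda,k}$ be the local system on it defined by $\chi_{\lambda,k}$. One component of the corresponding complex variety is a classifying space for $\Gamma_k$. We may assume that $\Omega=-\Omega$. By Poincar\'e duality and the comparison theorems, it then suffices to show that
\begin{equation}\label{eq-goal}
H^i_c(X_k,\cL_{\lambda,k})=0\qquad\text{for }i>n.
\end{equation}
By compactness we need this only for large $k$ and for $\lambda$ near a given $\lambda_0\in\Omega$.

\subsubsection{An open cover}
We view $\lambda_0$ as a linear form on $\operatorname{Lie}K_p$ through the factor at $v$, and extend scalars. It vanishes on $\fn_x$ exactly when $\tau(\xi_{\lambda_0})$ stabilizes the line $x$. Since $\delta(\lambda_0)=0$, this happens at finitely many classical points. Choose disjoint neighborhoods of them as in Theorem \ref{thm-HT}(1). Let $U_0\subseteq X^\tor_\infty$ be the preimage of their union.

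Let $y\notin U_0$. Choose an affinoid open subset of $X^\tor$ containing the image of $y$, on which the logarithmic tangent bundle is free and the boundary is defined by one equation. By Theorem \ref{thm-HT}(2), it carries a logarithmic vector field $\partial$ such that $\lambda_0(\theta(\partial))$ is non-zero at $y$. The complement of $U_0$ is quasi-compact. Hence it is covered by quasi-compact open sets $U_1,\dots,U_l$, lying over such affinoids, with vector fields $\partial_1,\dots,\partial_l$ and an integer $e\geq0$ such that
\begin{equation}\label{eq-e}
|p|^e\leq|\lambda(\theta(\partial_\alpha))|\leq|p|^{-e}\qquad\text{on }U_\alpha,\quad1\leq\alpha\leq l,
\end{equation}
for $\lambda=\lambda_0$. As $\theta(\partial_\alpha)$ is bounded on $U_\alpha$, the same inequalities hold for all $\lambda$ in a neighborhood of $\lambda_0$. We restrict $\lambda$ to that neighborhood.

Quasi-compact open sets come from finite level. After shrinking $K_p^v$, we may thus regard $U_0,\dots,U_l$ as an open cover of $X^\tor_{k_1}$, for some $k_1\geq4$. We may also assume that $U_0$ is the preimage of an affinoid open subset $U_0^*\subseteq X^*_{k_1}$. For $k\geq k_1$, push $\cL_{\lambda,k}$ forward to $X_{k_1}$, and let $\cF$ be its extension by zero to $X^\tor_{k_1}$. The group in \eqref{eq-goal} is $H^i(X^\tor_{k_1},\cF)$.

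\subsubsection{Vanishing along flows}
\begin{lemma}\label{lem-flow}
Let $U\subseteq U_\alpha$ be a quasi-compact open subset, where $\alpha\geq1$. Then $R\Gamma(U,\cF)=0$ for all large $k$, uniformly in $\lambda$.
\end{lemma}
\begin{proof}
The logarithmic vector field $\partial=\partial_\alpha$ lifts to an affinoid $U'\supseteq U$ in $X^\tor_{k_1}$. For some $\rho_0$, the series $\exp(s\partial)$ defines an action $a\colon D_{\rho_0}\times U'\to U'$. It multiplies an equation of the boundary by a unit, so it preserves the boundary and its complement. The set $U$ is a finite union of rational subsets. Hence it is stable under $D_\rho$ for all large $\rho$.

Let $c$ be as in Proposition \ref{prop-disc}, and put
$$j=2e+4,\qquad\rho=2k-j-e,\qquad M=k+c.$$
For large $k$, the set $U$ is stable under $D_\rho$, and $\rho\geq\rho_0+6\lceil M/4\rceil$. Consider the maps $a,\mathrm{pr}\colon D_{\rho+j}\times U\to U$. Restriction to $\{0\}\times U$ is a left inverse of
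$$R\Gamma(U,\cF)\to R\Gamma(D_{\rho+j}\times U,a^*\cF).$$
It therefore suffices to prove that $R\mathrm{pr}_*a^*\cF=0$.

The sheaf $\cF$ is overconvergent, and so are the sheaves $R^i\mathrm{pr}_*a^*\cF$. Their vanishing can be checked at geometric points $x$ of rank one, where the stalk is the cohomology of the fiber \cite[\S\S2.6, 8.2]{Hub}. If $x$ is in the boundary, then $\cF$ is zero on its orbit. Otherwise, let $C$ be the field of $x$, and pull back the $K_{k_1}$-torsor given by the tower at $v$ along the orbit map $D_{\rho_0}\to X_{k_1,C}$.

By Lemma \ref{lem-reduce}, the restriction of this torsor to $D_\rho$ is a disjoint union of $K_M$-torsors $P$. The pullback of $\cF$ to $D_\rho$ is a direct sum of local systems, each defined by one such $P$ and by $\chi_{\lambda,k}$. Identify $D_\rho$ with the unit disc by $s=p^\rho t$. The orbit map sends $\partial_s$ to $\partial$, so the Sen operator of $P$ satisfies $\theta(\partial_t)=p^\rho\theta(\partial)$. Now
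$$\rho+e=2k-j,\qquad\rho-e=2k-2j+4.$$
Thus \eqref{eq-e} gives \eqref{eq-bounds}. By Proposition \ref{prop-disc}, the cohomology of the fiber $D_{\rho+j}$ is zero.
\end{proof}

Apply Lemma \ref{lem-flow} to the finitely many intersections of the sets $U_0,\dots,U_l$ which involve some $U_\alpha$ with $\alpha\geq1$. For large $k$, the \v{C}ech spectral sequence gives
$$R\Gamma(X^\tor_{k_1},\cF)\simeq R\Gamma(U_0,\cF).$$
By proper base change, the derived pushforward of $\cF$ to $U_0^*$ is the extension by zero of a local system on a Zariski open subset. It is in particular a Zariski-constructible sheaf, defined over a finite subfield of $\Lambda$. On an affinoid of dimension $n$ over $\CC_p$, such a sheaf has no cohomology above degree $n$. This is the Artin vanishing theorem of \cite{Han} and \cite[\S7]{BM}. We obtain \eqref{eq-goal}, and Theorem \ref{thm-shimura} is proved.\qed

\section{Generic part of the cohomology of orthogonal locally symmetric spaces}
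We now pass to general signatures, and then deduce the theorems of the introduction. Recall that $b_{\sigma_0}\geq2$, and that $\beta(V)$ is defined by \eqref{eq-beta}.

\begin{thm}\label{thm-main}
Let $\mu\geq\beta(V)$ be an integer. Fix $K^v$, a multiplicative lattice $\cA$, and a compact set $\Omega\subseteq\cA^\vee$ on which $\delta\leq\mu-2$. Then there is $k_0$, independent of the $R$-algebra $\Lambda$, such that
$$H_i(\Gamma_k,\chi_{\lambda,k})=0\quad\text{and}\quad H^i(\Gamma_k,\chi_{\lambda,k}^{-1})=0$$
for all $k\geq k_0$, $\lambda\in\Omega$ and $i<m-\mu$.
\end{thm}

\subsection{Reductions}\label{sec-reductions}
For $k\geq2$, the group $\Gamma_k$ has a finite classifying space \cite{BS}. Its chain complex twisted by $\chi_{\lambda,k}$ is a finite free complex over $\ZZ[1/p,\mu_{p^k}]$. Suppose that its reduction at every maximal ideal has no homology below degree $m-\mu$. Then it is homotopy equivalent to a projective complex in degrees at least $m-\mu$. So it suffices to treat homology with $\Lambda=\overline\FF_\ell$, provided that $k_0$ does not depend on $\Lambda$.

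We use induction on $\mu$, for all $V$ at once. The case $\mu=2$ is Theorem \ref{thm-shimura}. Let $\mu\geq3$, and put $r=m-\mu$. We may assume that $r\geq1$. It suffices to treat a neighborhood of a given $\lambda_0\in\Omega$.

\subsection{Labelling a triangulation}
\subsubsection{Conditions at $v$}
Apply Lemma \ref{lem-position} to $\xi_{\lambda_0}$, with $\delta=\mu-2$. We obtain an open compact neighborhood $\Omega'$ of $\lambda_0$ in $\cA^\vee$, and non-empty open compact sets $O_1,\dots,O_r\subseteq V_v$, with the following property.
\begin{enumerate}
\item[(P)] Let $\lambda\in\Omega'$, let $I\subseteq\{1,\dots,r\}$ be non-empty, and let $u_c\in O_c$ for $c\in I$. Then $W=\langle u_c:c\in I\rangle^\perp$ is non-degenerate of dimension $m-|I|$, and $\delta(\lambda_W)\leq\mu-3$.
\end{enumerate}
Fix $j\geq2$ such that $K_j$ stabilizes $\Omega'$ and every $O_c$. Put $\Gamma=\Gamma_j$.

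\subsubsection{Conditions at the real places}
Let $\Sigma$ consist of the places $\sigma\neq\sigma_0$ with $b_\sigma>0$, together with $\sigma_0$ if $b_{\sigma_0}>2$. At every real place we have $a_\sigma\geq r$, so we can choose orthonormal vectors $f_{\sigma,1},\dots,f_{\sigma,r}$. For $\sigma\in\Sigma$, choose also a vector $e_\sigma$ of norm $-1$ orthogonal to them. Define $w_1,\dots,w_r\in V\otimes_\QQ\RR$ by
$$w_{c,\sigma}=\begin{cases}2e_\sigma+f_{\sigma,c},&\sigma\in\Sigma,\\ f_{\sigma,c},&\sigma\notin\Sigma.\end{cases}$$
At $\sigma\in\Sigma$, the span of a non-empty set of these vectors contains a negative vector and lies in a space of signature $(r,1)$. It is therefore non-degenerate, with exactly one negative direction. Signature conditions are open. So there are open neighborhoods $B_c$ of $w_c$ with the following property.
\begin{enumerate}
\item[(R)] Let $I$ be non-empty, and let $u_c\in B_c$ for $c\in I$. Then the Gram matrix of $(u_c)_{c\in I}$ has signature $(|I|-1,1)$ at $\sigma\in\Sigma$, and $(|I|,0)$ at the other real places.
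\end{enumerate}
Choose smaller open neighborhoods $B'_c$ of $w_c$, and a neighborhood $\mathcal N$ of $1$ in $\sG(\RR)^+$, such that $\mathcal NB'_c\subseteq B_c$.

\subsubsection{The complex of labels}
The manifold $\Gamma\backslash\sG(\RR)^+$ is a $K_\infty$-bundle over a locally symmetric space, so it has the homotopy type of a finite complex \cite{BS}. Choose a homotopy equivalence from a finite simplicial complex to it. Pull back the $\Gamma$-covering $\sG(\RR)^+$, and let $T$ be the $(r-1)$-skeleton of the result. Thus $T$ is a free $\Gamma$-complex with finitely many orbits of simplices, and it comes with a continuous equivariant map
$$g\colon T\to\sG(\RR)^+.$$
For any subgroup of $\Gamma$ and any coefficient module, $g$ induces a surjection on equivariant homology in degrees less than $r$.

After enough barycentric subdivisions, $g(x)^{-1}g(x')\in\mathcal N$ whenever $x$ and $x'$ are vertices of one simplex. We subdivide at least once, and give a vertex $x$ the \emph{color} $c(x)=s+1$ if it is the barycenter of an $s$-simplex in the last subdivision. Colors lie in $\{1,\dots,r\}$ and are $\Gamma$-invariant. The vertices of a simplex have distinct colors.

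The space $V$ is dense in $(V\otimes_\QQ\RR)\times V_v$. For one vertex $x$ in each $\Gamma$-orbit, choose $y(x)\in V$ with
\begin{equation}\label{eq-label}
y(x)\in g(x)B'_{c(x)}\qquad\text{and}\qquad y(x)\in O_{c(x)}.
\end{equation}
Extend this by $y(\gamma x)=\gamma y(x)$. Then \eqref{eq-label} holds at all vertices, because $\Gamma$ stabilizes each $O_c$.

Let $Z$ be the image of $T$ under $x\mapsto(c(x),y(x))$. That is, $Z$ is the simplicial complex whose simplices are the sets $\{(c(x),y(x)):x\in z\}$, for $z$ a simplex of $T$. The map $T\to Z$ is $\Gamma$-equivariant, and $Z$ has finitely many orbits of simplices.

\begin{lemma}\label{lem-stabilizer}
Let $z$ be an $s$-simplex of $Z$, and let $W\subseteq V$ be the orthogonal complement of its vectors.
\begin{enumerate}
\item The space $W$ is non-degenerate of dimension $m-s-1\geq3$. It has at least two negative directions at $\sigma_0$, and $\beta(W)\leq\mu-1$.
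\item For $\lambda\in\Omega'$, we have $\delta(\lambda_{W_v})\leq\mu-3$.
\item The stabilizer of $z$ in $\Gamma$ is $\Gamma\cap\SO(W)$, and it fixes $z$ pointwise.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $x_0,\dots,x_s$ span a simplex of $T$ which maps onto $z$. Then
$$g(x_0)^{-1}y(x_i)\in\mathcal NB'_{c(x_i)}\subseteq B_{c(x_i)}.$$
By (R), the number of negative directions of $W$ is $b_\sigma-1$ for $\sigma\in\Sigma$, and $b_\sigma$ otherwise. Hence $\beta(W)=\max(\beta(V)-1,2)$, which gives (1). Part (2) is (P). For (3), an element which stabilizes $z$ preserves colors, so it fixes each of the vectors.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}
Let $k\geq j$ and $\lambda\in\Omega'$, and write $\chi=\chi_{\lambda,k}$.

\begin{prop}\label{prop-Z}
For large $k$, uniformly in $\lambda$ and $\Lambda$, the equivariant homology $H_i^{\Gamma_k}(Z,\chi)$ vanishes for $i<r$.
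\end{prop}
\begin{proof}
There is a spectral sequence
$$E^1_{s,t}=\bigoplus_zH_t(\operatorname{Stab}_{\Gamma_k}(z),\chi)\ \Longrightarrow\ H^{\Gamma_k}_{s+t}(Z,\chi),$$
where $z$ runs over the $\Gamma_k$-orbits of $s$-simplices. Fix representatives for the finitely many $\Gamma$-orbits. Write $z=\gamma z_0$, with $\gamma\in\Gamma$ and $z_0$ one of these, and let $W$ be the space attached to $z_0$. As $\Gamma_k$ is normal in $\Gamma$, conjugation identifies the summand indexed by $z$ with
\begin{equation}\label{eq-summand}
H_t\big(\Gamma_k\cap\SO(W),\chi_{\lambda',k}\big),\qquad\lambda'=\lambda\circ\Ad(\gamma)\in\Omega'.
\end{equation}

At each real place, $\pi_0(\SO(W_\sigma))$ injects into $\pi_0(\SO(V_\sigma))$. Indeed, a non-trivial component contains the product of the reflections in a positive and a negative vector. So by \eqref{eq-restrict}, the groups $\Gamma_k\cap\SO(W)$ are those attached to $W$, to the lattice $\cA_{W_v}$, and to a fixed level away from $v$. The restrictions to $\cA_{W_v}$ of the elements of $\Omega'$ form a compact set, independent of $k$.

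By Lemma \ref{lem-stabilizer}, the induction hypothesis applies to these data with $\mu-1$ in place of $\mu$. For large $k$, it shows that \eqref{eq-summand} vanishes when
$$t<(m-s-1)-(\mu-1)=r-s.$$
Only finitely many spaces $W$ occur. Hence $E^1_{s,t}=0$ for $s+t<r$ and all large $k$.
\end{proof}

Let $k$ be as in Proposition \ref{prop-Z}. We prove that $H_i(\Gamma_k,\chi)=0$ for $i<r$, by induction on $i$. The group $\sG(\RR)^+$ is connected, so $\Gamma_k$ acts trivially on its homology. There is thus a spectral sequence
$$E^2_{s,t}=H_s(\Gamma_k,\chi)\otimes_\Lambda H_t(\sG(\RR)^+,\Lambda)\ \Longrightarrow\ H^{\Gamma_k}_{s+t}(\sG(\RR)^+,\chi).$$
The columns with $s<i$ vanish by induction. Hence the edge map
$$H_i^{\Gamma_k}(\sG(\RR)^+,\chi)\to H_i(\Gamma_k,\chi)$$
is surjective. By the choice of $T$, so is the map $H_i^{\Gamma_k}(T,\chi)\to H_i(\Gamma_k,\chi)$ induced by the projection of $T$ to a point. This projection factors through $Z$, and $H_i^{\Gamma_k}(Z,\chi)=0$. This completes the proof.\qed

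\subsection{Torsion vanishing}
\begin{prop}\label{prop-types}
Fix $K^v$, $\cA$ and $\lambda\in\cA^\vee$. Let $i<m-\max(\beta(V),\delta(\lambda)+2)$. Then the $(K_k,\chi_{\lambda,k})$-eigenspace of $H^i(K^v,\Lambda)$ is zero for all large $k$.
\end{prop}
\begin{proof}
Let $k\geq2$. Since $K_k$ is pro-$p$ and $p$ is invertible in $\Lambda$, this eigenspace is the $i$-th cohomology of $Y_{K^vK_k}$ with coefficients in a rank one local system. Choose representatives $g_1,\dots,g_l$ for $\sG(\QQ)^+\backslash\sG(\AAA_f)/K^vK_2$. Every component of $Y_{K^vK_k}$ is represented by $g_\alpha\kappa$, for some $\alpha$ and some $\kappa\in K_2$.

That component is a classifying space for $\sG(\QQ)^+\cap g_\alpha K^vK_kg_\alpha^{-1}$. This is the group $\Gamma_k$ attached to the conjugates of $K^v$ and $\cA$ by $g_\alpha$. The local system is given by one of the linear forms $\pm\lambda\circ\Ad(g_{\alpha,v}\kappa)^{-1}$. For each $\alpha$ these form a compact set, on which $\delta=\delta(\lambda)$. Theorem \ref{thm-main} now applies.
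\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-whittaker}]
By Example \ref{eg-delta}, either hypothesis on $\xi$ gives $i<m-2-\delta(\xi)$. In the regular case we use $r(V)\leq m-2$. Take $\cA$ and $\lambda$ as in Lemma \ref{lem-rodier}. Proposition \ref{prop-types} verifies the hypothesis of that lemma for $\pi=H^i(K^v,\Lambda)$, so $\pi_{N,\psi_\xi}=0$. The last assertion follows because twisted coinvariants are exact when $p$ is invertible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-hecke}]
Take the Whittaker pair used in Lemma \ref{lem-delta}, and let $i<r(V)$. As in the previous proof, \eqref{eq-average} holds for $\pi=H^i(K^v,\Lambda)$ and all large $k$. Fix such a $k$, and a subgroup $K'$, as in Lemma \ref{lem-delta}.

For $n\in N_k$, let $\iota_n\colon H^i(Y_K,\Lambda)\to H^i(Y_{K^vK'},\Lambda)$ be translation by $n$ followed by pullback. Since $K'$ is pro-$p$, the target injects into $\pi$. Hence \eqref{eq-average} gives
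$$\sum_{n\in N_k/(N\cap K_v)}\psi_\xi(n)^{-1}\iota_n=0.$$
The composite of $\iota_n$ with the trace map from $Y_{K^vK'}$ to $Y_K$ is the operator
$$[K_v\cap nK_vn^{-1}:K']\,[K_vnK_v].$$
By Lemma \ref{lem-delta}, $\Delta_v$ acts by zero on $H^i(Y_K,\Lambda)$.

The manifold $Y_K$ is oriented, so $H^{d-i}_c(Y_K,\Lambda)\simeq H_i(Y_K,\Lambda)$. The operator $\Delta_v$ is fixed by $[K_vgK_v]\mapsto[K_vg^{-1}K_v]$, because the adjoint representation is self-dual. The argument above works with coefficients in any $R$-module, by the first paragraph of \S\ref{sec-reductions}. Apply it to $\Lambda'=\Hom_\ZZ(\Lambda,\QQ/\ZZ)$. Since
$$H^i(Y_K,\Lambda')=\Hom_\ZZ(H_i(Y_K,\Lambda),\QQ/\ZZ),$$
we conclude that $\Delta_v$ also annihilates $H^{d-i}_c(Y_K,\Lambda)$.
\end{proof}

\begin{thebibliography}{DvHKZ24}

\bibitem[AS11]{AS}
A.~Abbes and T.~Saito.
Ramification and cleanliness.
{\em Tohoku Math. J.}, 63:775--853, 2011.

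\bibitem[ABFG21]{ABFG}
M.~Ab\'ert, N.~Bergeron, M.~Fraczyk, and D.~Gaboriau.
On homology torsion growth, 2021. arXiv:2106.13051.

\bibitem[AHTW26]{AHTW}
L.~A'Campo, B.~Hevesi, J.~A. Thorne, and D.~Whitmore.
Local-global compatibility of automorphic Galois representations over CM fields at $p$, 2026. arXiv:2607.11763.

\bibitem[BMM17]{BMM}
N.~Bergeron, J.~Millson, and C.~Moeglin.
Hodge type theorems for arithmetic manifolds associated to orthogonal groups.
{\em Int. Math. Res. Not.}, 2017(15):4495--4624, 2017.

\bibitem[BM21]{BM}
B.~Bhatt and A.~Mathew.
The arc-topology.
{\em Duke Math. J.}, 170:1899--1988, 2021.

\bibitem[BS73]{BS}
A.~Borel and J.-P. Serre.
Corners and arithmetic groups.
{\em Comment. Math. Helv.}, 48:436--491, 1973.

\bibitem[BP21]{BP}
G.~Boxer and V.~Pilloni.
Higher Coleman theory, 2021. arXiv:2110.10251.

\bibitem[CG18]{CG}
F.~Calegari and D.~Geraghty.
Modularity lifting beyond the Taylor--Wiles method.
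{\em Invent. Math.}, 211:297--433, 2018.

\bibitem[CHZ26]{CHZ}
A.~Caraiani, L.~Hamann, and M.~Zhang.
Intersection cohomology of Igusa stacks, 2026. arXiv:2607.25889.

\bibitem[CS17]{CS17}
A.~Caraiani and P.~Scholze.
On the generic part of the cohomology of compact unitary Shimura varieties.
{\em Ann. of Math.}, 186:649--766, 2017.

\bibitem[CS24]{CS24}
A.~Caraiani and P.~Scholze.
On the generic part of the cohomology of non-compact unitary Shimura varieties.
{\em Ann. of Math.}, 199:483--590, 2024.

\bibitem[DvHKZ24]{DHKZ}
P.~Daniels, P.~van Hoften, D.~Kim, and M.~Zhang.
Igusa stacks and the cohomology of Shimura varieties, 2024. arXiv:2408.01348.

\bibitem[Fal05]{Fal}
G.~Faltings.
A $p$-adic Simpson correspondence.
{\em Adv. Math.}, 198:847--862, 2005.

\bibitem[GL87]{GL}
M.~Green and R.~Lazarsfeld.
Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville.
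{\em Invent. Math.}, 90:389--407, 1987.

\bibitem[HL23]{HL}
L.~Hamann and S.~Y. Lee.
Torsion vanishing for some Shimura varieties, 2023. arXiv:2309.08705.

\bibitem[Han20]{Han}
D.~Hansen.
Vanishing and comparison theorems in rigid analytic geometry.
{\em Compos. Math.}, 156:299--324, 2020.

\bibitem[HJ20]{HJ}
D.~Hansen and C.~Johansson.
Perfectoid Shimura varieties and the Calegari--Emerton conjectures, 2020. arXiv:2011.03951.

\bibitem[Hub96]{Hub}
R.~Huber.
{\em \'Etale cohomology of rigid analytic varieties and adic spaces}.
Vieweg, 1996.

\bibitem[vdK80]{vdK}
W.~van der Kallen.
Homology stability for linear groups.
{\em Invent. Math.}, 60:269--295, 1980.

\bibitem[Kos21]{Kos}
T.~Koshikawa.
On the generic part of the cohomology of local and global Shimura varieties, 2021. arXiv:2106.10602.

\bibitem[LM15]{LM}
E.~Lapid and Z.~Mao.
A conjecture on Whittaker--Fourier coefficients of cusp forms.
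{\em J. Number Theory}, 146:448--505, 2015.

\bibitem[MW87]{MW}
C.~Moeglin and J.-L. Waldspurger.
Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques.
{\em Math. Z.}, 196:427--452, 1987.

\bibitem[Pan22]{Pan}
L.~Pan.
On locally analytic vectors of the completed cohomology of modular curves.
{\em Forum Math. Pi}, 10:e7, 2022.

\bibitem[Pen25]{Pen}
H.~Peng.
Fargues--Scholze correspondence and endoscopic classification for special orthogonal and unitary groups, 2025. arXiv:2503.04623.

\bibitem[Rod75]{Rod}
F.~Rodier.
Mod\`ele de Whittaker et caract\`eres de repr\'esentations.
In {\em Non-commutative harmonic analysis}, Lecture Notes in Math. 466, pages 151--171. Springer, 1975.

\bibitem[RC22a]{RC1}
J.~E. Rodr\'iguez Camargo.
Geometric Sen theory over rigid analytic spaces, 2022. arXiv:2205.02016.

\bibitem[RC22b]{RC2}
J.~E. Rodr\'iguez Camargo.
Locally analytic completed cohomology, 2022. arXiv:2209.01057.

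\bibitem[Sch13a]{Sch13}
P.~Scholze.
$p$-adic Hodge theory for rigid-analytic varieties.
{\em Forum Math. Pi}, 1:e1, 2013.

\bibitem[Sch13b]{SchSurvey}
P.~Scholze.
Perfectoid spaces: a survey.
In {\em Current developments in mathematics 2012}, pages 193--227. International Press, 2013.

\bibitem[Sch15]{Sch15}
P.~Scholze.
On torsion in the cohomology of locally symmetric varieties.
{\em Ann. of Math.}, 182:945--1066, 2015.

\bibitem[YZ25]{YZ}
X.~Yang and X.~Zhu.
On the generic part of the cohomology of Shimura varieties of abelian type, 2025. arXiv:2505.04329.

\end{thebibliography}
\end{document}
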